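\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bs}{\backslash}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\frakD}{\mathfrak{D}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\Uni}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\Hcm}{\operatorname{Hg}^{\mathrm{cm}}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
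\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Products of Heegner points]{On products of Heegner points and Beilinson's conjecture for zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson's conjecture predicts that the zero-cycle $([P]-[0])\times([P']-[0])$ on a product of abelian varieties over $\overline{\Q}$ is rationally trivial. We prove this when $P$ and $P'$ are Heegner points for a CM field $E$ and $P'$ comes from modular forms with complex multiplication by $E$. The conductors are arbitrary and no traces are taken. For products of a non-CM and a CM elliptic curve, this gives the conjecture on groups of infinite rank in anticyclotomic towers. We lift the cycles to a formal Picard modular form, prove that it is a cusp form, and show by the doubling method that it vanishes.
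\end{abstract}

\maketitle

\section{Introduction}

Beilinson \cite{Be} conjectured that the Albanese map of a smooth projective variety over $\overline{\Q}$ is injective on zero-cycles of degree zero modulo rational equivalence. For two abelian varieties $A$ and $A'$ this predicts that
\[
Z(P,P')=[(P,P')]-[(P,0)]-[(0,P')]+[(0,0)]\in\CH_0(A\times A')
\]
vanishes for all algebraic points $P$ and $P'$, although it is non-zero for very general complex points. The prediction has been confirmed for the rational points of many pairs of elliptic curves by Love \cite{Lo} and by Gazaki and Love \cite{GL1,GL2}, who construct suitable curves through the given points. In this paper we prove it for all pairs of Heegner points attached to one CM field, provided that one of the two comes from modular forms with complex multiplication by that field.

To state the result we need some notation. Let $F$ be a totally real field of degree $d$ with a fixed real place $\iota$. Let $E\subset\C$ be a totally imaginary quadratic extension, embedded above $\iota$, and let $\eta$ be its quadratic character. Let $B$ be a quaternion algebra over $F$ which is split at $\iota$ and ramified at the other real places. By a \emph{Shimura curve} we mean a connected component $C$ of the complex Shimura curve of $B^\times$ of some sufficiently small level, with the cusps added if there are any. Its Hodge class $\xi_C\in\Pic(C)_\Q$ is the multiple of degree one of $K_C+(\text{cusps})$. We write $H^1_E(C)\subset H^1(C,\C)$ for the subspace spanned by the holomorphic and antiholomorphic cusp forms of weight $2$ in the automorphic representations $\Pi$ with $\Pi\otimes\eta\simeq\Pi$. It is a rational Hodge substructure.

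For a complex abelian variety $A$ we put
\[
\Mor^0(C,A)=\{a\in\Mor(C,A)\otimes\Q;\; a(\xi_C)=0\}.
\]
A point of $A(\C)$ is a \emph{Heegner point} if its image in $A(\C)\otimes\Q$ is a sum of values $a(z)$, where $C$ is any Shimura curve, $a\in\Mor^0(C,A)$, and $z\in C$ has complex multiplication by $E$. The Heegner points form a group $\Hg(A)$. If we admit only those $a$ with $a^*H^1(A)\subset H^1_E(C)$, we obtain a subgroup $\Hcm(A)$. Both groups are functorial in $A$, and they consist of algebraic points when $A$ is defined over $\overline{\Q}$.

We study $Z(P,P')$ by means of a theta lift with values in the Chow group. Suppose first that $P=a(z)$ and $P'=a'(z)$ come from the same point of the same curve. The map $z\mapsto Z(a(z),a'(z))$ respects rational equivalence. Its values on special divisors are therefore the coefficients of a modular form on $\Uni(1,1)$. If $a'$ comes from $H^1_E(C)$, then $a'(z)$ contains a theta constant as a factor (Proposition \ref{factor}). On replacing the constant by the theta function, we get a formal Fourier--Jacobi series on $\Uni(2,1)$, an arithmetic analogue of the Kudla lift \cite{Ku1}. We prove that it is a cusp form (Theorem \ref{conv}). Its local components are theta lifts from Hermitian planes which do not come from any global plane. On the other hand, its standard $L$-function has a pole at $s=1$, and by the doubling method it must be a lift from a global plane. So it vanishes, and this leads to the following theorem (see Section \ref{sect:lift}).

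\begin{theorem}\label{main}
Let $A$ and $A'$ be abelian varieties over $\overline{\Q}$ or $\C$. If $P\in\Hg(A)$ and $P'\in\Hcm(A')$, then $Z(P,P')=0$ in $\CH_0(A\times A')$.
\end{theorem}

The two points may come from different quaternion algebras. There is no hypothesis on ranks, levels or conductors, and $A$ need not have complex multiplication. If we take $A=A'$ and push forward by the group law, we obtain:

\begin{corollary}
A zero-cycle of degree zero which is supported on $\Hcm(A')$ and has sum $0$ in $A'$ is rationally equivalent to zero.
\end{corollary}

The theorem does not give Beilinson's conjecture for all points of $A\times A'$. It also leaves open the case where neither point comes from forms with complex multiplication.

Heegner points were first used on this problem by Prasanna and Srinivas, in unpublished work on particular pairs of elliptic curves (see \cite{Lo}). Qiu \cite{Qi} proved the vanishing of the Faber--Pandharipande cycle on squares of Shimura curves with real multiplication, and Proposition \ref{FP} below is a variant of his result. The idea of combining special cycles with maps to CM abelian varieties, so as to obtain a series on an odd unitary group, appears in Liu's mixed arithmetic theta lifting \cite{Li3}, see also \cite{Li2}. The convergence of formal Fourier--Jacobi series is known for tube domains of higher rank by the work of Bruinier and Raum \cite{BR}, Pollack \cite{Po}, and Raum \cite{Ra}. We use Pollack's idea of a quantitative Sturm bound. Our group has rank one, however, and the remaining steps are different.

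\subsection{Elliptic curves over ring class fields}

Here we take $F=\Q$. Let $A$ be an elliptic curve over $\Q$ without complex multiplication. Let $A'$ be an elliptic curve over $\Q$ with complex multiplication by $E$ and Hecke character $\lambda$. For a ring class field $L$ of $E$ we decompose $A(L)\otimes\C$ and $A'(L)\otimes\C$ according to the characters $\chi$ of $\Gal(L/E)$. Let $A(L)_1$ be the group of points whose $\chi$-component is zero whenever $L(A/E,\chi,s)$ has a multiple zero at $s=1$. Let $A'(L)_1$ be the group of points whose $\chi$-component is zero whenever $L(\lambda\chi,s)$ or $L(\bar\lambda\chi,s)$ has a multiple zero at $s=1$.

\begin{corollary}\label{ell}
The Albanese map of $A\times A'$ is injective on the classes of zero-cycles of degree zero supported on $A(L)_1\times A'(L)_1$.
\end{corollary}

\begin{proof}
On an elliptic curve $P\mapsto[P]-[0]$ is additive. So it is enough to show that $A(L)_1\subset\Hg(A)$ and $A'(L)_1\subset\Hcm(A')$. The $\chi$-part of $A(L)\otimes\C$ is zero if $L(A/E,\chi,1)\neq0$ by \cite{Ne2}. If the zero is simple, it is spanned by a Heegner point, by the Gross--Zagier formula \cite{YZZ} and by \cite{Ne1}. This gives the first inclusion.

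By Faltings' theorem, the simple factors of the Weil restriction of $A'$ from $L$ to $\Q$ are the abelian varieties $A_g$ of the newforms $g$ attached to the characters $\lambda\chi$. These forms have weight $2$ and trivial character. It suffices to show that $A_g(\Q)\subset\Hcm(A_g)$ if $L(g,s)$ vanishes to order at most one at $s=1$. By \cite{KL} this order is the dimension of $A_g(\Q)\otimes\Q$ over the Hecke field. So we may assume that the order is one, and we need one point of infinite order.

We use a device of \cite{BDP}. Choose a quadratic character $\varepsilon$ with $L(g\otimes\varepsilon,1)\neq0$ (see \cite{FH}), and a Hecke character $\nu$ of $E$ of finite order with $\nu/\nu^c=\varepsilon\circ N_{E/\Q}$. Let $g_0$ be the newform attached to $\lambda\chi\nu^{-1}$. Then
\[
L(g_0/E,\nu,s)=L(g,s)L(g\otimes\varepsilon,s)
\]
has a simple zero. By \cite{YZZ}, Theorems 1.2 and 1.3, some Heegner point on $A_{g_0}$ has a non-zero $\nu$-component. It gives a rational point of infinite order in the group $\Hcm$ of the Weil restriction to $\Q$ of the twist of $A_{g_0}$ by $\nu$. That variety is isogenous to a product of copies of $A_g$ and $A_{g\otimes\varepsilon}$, and $A_{g\otimes\varepsilon}(\Q)$ is finite.
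\end{proof}

\begin{corollary}
Assume that the primes of bad reduction of $A$ split in $E$. Let $p\geq5$ be inert in $E$ and of good reduction for $A'$, and let $E_\infty$ be the anticyclotomic $\Z_p$-extension of $E$. There are subgroups $M\subset A(E_\infty)$ and $M'\subset A'(E_\infty)$, both of infinite rank and finite corank, such that $Z(P,P')=0$ for all $P\in M$ and $P'\in M'$.
\end{corollary}

\begin{proof}
For almost all characters $\chi$ of finite order of $\Gal(E_\infty/E)$, the function $L(A/E,\chi,s)$ has a simple zero at $s=1$ by \cite{CV}, and $L(\lambda\chi,s)$ has at most a simple zero by \cite{Roh}. The sign of the latter alternates with the exponent of the conductor of $\chi$, see \cite{Gr}. We take the unions of the groups in Corollary \ref{ell}.
\end{proof}

\section{Theta functions and poles of $L$-functions}\label{sect:theta}

We write $\A$ for the adeles of $F$ and $\psi$ for the standard character of $\A/F$. Let $V$ be a Hermitian and $W$ a skew-Hermitian space over $E$. Choose unitary Hecke characters $\chi_V,\chi_W$ of $E$ which restrict to $\eta^{\dim V}$ and $\eta^{\dim W}$. They determine a Weil representation $\omega=\omega_{V,W}$ of $\Uni(V)(\A)\times\Uni(W)(\A)$, see \cite{HKS}. The action of $\Uni(V)$ depends only on $\chi_W$, and that of $\Uni(W)$ only on $\chi_V$. The Heisenberg group of $V\otimes W$ acts on the same space, by operators which we denote by $r$. The theta functional $\theta$ on $\omega$ is invariant under the rational points of all three groups. For an orthogonal sum $V_1\oplus V_2$, both $\omega$ and $\theta$ are tensor products.

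We need the following results. They also hold with the roles of $V$ and $W$ exchanged. All $L$-functions are standard ones, and $S$ is a large finite set of places.

\begin{theorem}\label{theta}
Let $\dim W=n$ and $\dim V=n-1$.
\begin{enumerate}
\item[(i)] {\rm(\cite{Ku2}, \cite{Mi}.)} If $v\notin S$ and $\sigma_v\otimes\pi_v$ is an irreducible unramified quotient of $\omega_v$, then
\[
L(s,\pi_v\times\chi_V^{-1})=\zeta_{E,v}(s)\,L(s,\sigma_v\times\chi_W^{-1}).
\]
\item[(ii)] {\rm(\cite{Li2}, Theorem B.4, and \cite{Wu}.)} Let $\pi$ be an irreducible space of cusp forms on $\Uni(W)$, and let $\chi$ restrict to $\eta^{n-1}$. Assume that $L^S(s,\pi\times\chi^{-1})$ has a pole at $s=1$. Then there is a space $V'$ of dimension $n-1$ such that $\pi$ is not orthogonal to the functions $g\mapsto\theta(\omega_{V',W}(g)\varphi)$, where $\chi_{V'}=\chi$. In particular $\pi$ is a quotient of $\omega_{V',W}$.
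\item[(iii)] {\rm(\cite{SZ}.)} Let $v$ be any place and fix $\chi_V$. An irreducible representation of $\Uni(W_v)$ is a quotient of $\omega_v$ for at most one isometry class of spaces $V_v$ of dimension $n-1$.
\end{enumerate}
\end{theorem}

Part (ii) is the unitary case of the criterion which Kudla and Rallis \cite{KR} obtained from the doubling integral and the regularized Siegel--Weil formula. Part (iii) holds because the first occurrences in two different Witt towers add up to at least $2n+2$.

From now on $W$ is a line and $\mu=\chi_W$. At a real place we use the Fock model, whose vacuum vector we denote by $1$. If $V_v$ is positive definite, then $\Uni(V_v)$ acts on $1$ by a power of the determinant. This power is trivial for exactly one choice of $\mu_v$, namely one of the two characters $(z/|z|)^{\pm1}$, according to the sign of $W_v$. We call $\mu$ \emph{adapted} to $W$ if this choice is made at every real place. We write $\calS_V$ for the finite part of $\omega_{V,W}$. If $\ell_+$ is a totally positive line, we put
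\[
\theta_0(\varphi)=\theta(1\otimes\varphi),\qquad\varphi\in\calS_{\ell_+}.
\]
This functional is non-zero, as one sees in the Schr\"odinger model by taking the characteristic function of a small neighborhood of $0$.

Let $W_3=Ee\oplus W\oplus Ee'$, where $e,e'$ is a hyperbolic pair. We put $G=\Uni(W_3)$ and $G_1=\Uni(Ee\oplus Ee')$. The stabilizer $\calB$ of $Ee$ is generated by unipotent elements $n(u,b)$, with $u\in W$ and $b\in F$, and by the elements $m(\alpha,\zeta)$ which act by $\alpha\in E^\times$ on $e$ and by $\zeta\in E^1$ on $W$. Assume that $\dim V=2$, $\chi_V=1$ and $\chi_{W_3}=\mu$. In the mixed model, $\omega_{V,W_3}$ consists of the Schwartz functions $\Phi$ on $V(\A)$ with values in $\omega_{V,W}$. The group $G_1$ acts on the variable by its Schr\"odinger representation, and in suitable coordinates
\begin{equation}\label{mixed}
\begin{aligned}
(\omega(n(u,b))\Phi)(x)&=\psi(b\,(x,x))\,r(x\otimes u)\Phi(x),\\
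(\omega(m(\alpha,\zeta))\Phi)(x)&=|\alpha|_E\,\omega_{V,W}(\zeta)\Phi(\alpha x),\\
(\omega(h)\Phi)(x)&=\omega_{V,W}(h)\Phi(h^{-1}x),\qquad h\in\Uni(V).
\end{aligned}
\end{equation}
The same formulas hold at each place. The group $\Uni(W)=E^1$ acts on $\omega_{V,W}$ like the center of $\Uni(V)$, up to an automorphic character whose local components depend only on $\mu$, and not on the isometry class of $V_v$ (see \cite{GI}, Section 5.2).

\section{Special one-forms and Heegner points}\label{sect:forms}

Let $\mu$ be adapted to $W$. We call a Hermitian space $V$ of dimension $m$ \emph{admissible} if it has signature $(m-1,1)$ at $\iota$ and is positive definite at the other real places. We only need $m\leq3$. For $m=2,3$ we put $H=\Uni(V)$, we let $D$ be the ball of negative lines in $V_\iota$, and we write $X_V$ for the tower of varieties
\[
X_{V,K}=H(F)\bs D\times H(\A_f)/K
\]
with $K$ neat. By strong approximation, $\SU(V)(\A_f)$ acts trivially on the locally constant functions on $X_V$. We write $H^1(X_V)$ for the direct limit of the first cohomology groups of the smooth toroidal compactifications. For $m=3$ this is also the cohomology of the open surfaces, since the boundary curves are disjoint and have negative self-intersection.

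We recall the one-forms of Kazhdan \cite{Ka}. Write $V=\ell\oplus V_+$ with an admissible line $\ell$, and take $\ell$ as the base point of $D$. Its complexified tangent space is $\frakp=\frakp^+\oplus\frakp^-$. The Fock model at $\iota$ is $\C[w_0,\dots,w_{m-1}]$. Up to a complex conjugation, which depends on the sign of $W_\iota$, the group $\Uni(V_{+,\iota})$ acts on $w_1,\dots,w_{m-1}$ by the standard representation, and $\zeta\in\Uni(\ell_\iota)$ acts on $w_0^k\C[w_1,\dots,w_{m-1}]$ by $\zeta^{-k-1}$. So the span of $w_1,\dots,w_{m-1}$ is isomorphic to $\frakp^+$ or $\frakp^-$. This gives an invariant one-form $\varphi_V$ on $D$ with values in $\omega_\iota$, unique up to a scalar. It is closed, because no constituent of $\bigwedge^2\frakp$ occurs in the Fock model. Using the vacuum at the other real places, we get closed one-forms
\[
\vartheta(\varphi)(z,h)=\theta\big(\varphi_V(z)\otimes\omega(h)\varphi\big),\qquad\varphi\in\calS_V,
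\]
on $X_V$. They are holomorphic or antiholomorphic, and $\vartheta$ is $H(\A_f)$-equivariant. Let $V$ be a plane and $\ell_+$ a totally positive line. We may normalize $\varphi_{V\oplus\ell_+}$ so that it restricts to $\varphi_V\otimes1$. Then
\begin{equation}\label{restr}
\vartheta(\varphi\otimes\varphi')|_{X_V}=\theta_0(\varphi')\,\vartheta(\varphi).
\end{equation}
In particular the class of $\vartheta(\varphi)$ lies in $H^1(X_V)$ also for $m=2$.

We compare these curves with the ones of the introduction. Given an embedding $E\to B$, write $B=E\oplus Ej$. The reduced norm makes $B$ an admissible plane $V$, and $\SU(V)$ is the group $B^1$ of elements of norm one. Every admissible plane arises in this way up to a totally positive scalar, and such a scalar does not change $X_V$. After conjugating the embedding if necessary, we can identify $D$ holomorphically with a given half plane so that the line $Ej$ goes to the fixed point of $E^\times$. The components of $X_V$ are quotients of $D$ by congruence subgroups of $B^1$. Each Shimura curve for $B$ is covered by the identity component of some $X_{V,K}$. Conversely, by Chevalley's theorem on units, each component of $X_{V,K}$ is covered by a Shimura curve. These coverings are \'etale away from the cusps and respect the Hodge classes. We define $\Mor^0(X_V,A)$ component by component. Rescaling $V$, we find:

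\begin{lemma}\label{compare}
Fix an admissible line $\ell$. The space $\Hg(A)\otimes\Q$ is spanned by the values $a([\ell,1])$, where $V=\ell\oplus\ell_+$ for some totally positive line $\ell_+$ and $a\in\Mor^0(X_V,A)$. The same holds for $\Hcm(A)$ if we require that $a^*H^1(A)\subset H^1_E(X_V)$.
\end{lemma}

Here $H^1_E(X_V)$ is defined as follows. A cuspidal representation $\sigma$ of $H(\A)$ lies in the restriction of a representation $\Pi\otimes\nu$ of the similitude group $(B^\times\times E^\times)/F^\times$. Its base change is a twist of the base change of $\Pi$ to $E$. So it is a sum of two characters if and only if $\Pi\otimes\eta\simeq\Pi$. We let $H^1_E(X_V)$ be the contribution of these $\sigma$. The condition says that the adjoint $L$-function twisted by $\eta$ has a pole at $s=1$. Hence it can be read off from the restriction to $B^1(\A)$, and $H^1_E$ is compatible with the above coverings.

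\begin{proposition}\label{span}
For an admissible plane $V$, the space $H^1_E(X_V)$ is spanned by the forms $\vartheta(\varphi)$ for all adapted pairs $(W,\mu)$.
\end{proposition}

\begin{proof}
If $\sigma$ contributes to $\vartheta(\calS_V)$, then $L^S(s,\sigma\times\mu^{-1})$ has a pole at $s=1$ by Theorem \ref{theta}(i). So its base change is not cuspidal, and $\vartheta(\calS_V)\subset H^1_E(X_V)$.

For the converse it suffices to show that no irreducible space $\sigma$ of cusp forms which contributes to $H^1_E(X_V)$ is orthogonal to all $\vartheta(\varphi)$. Let $\mu_1\boxplus\mu_2$ be its base change. At each real place, $\mu_1$ and $\mu_2$ are the two characters $(z/|z|)^{\pm1}$. The pair is conjugate self-dual, so each $\mu_i$ is conjugate self-dual and restricts to $\eta$. The function $L^S(s,\sigma\times\mu_i^{-1})$ has a pole at $s=1$. By Theorem \ref{theta}(ii), the theta functions of some pair $(W_i,\mu_i)$ project onto $\sigma$.

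At a real place $v\neq\iota$ the representation $\sigma_v$ is trivial, so $\mu_i$ is adapted there. The sign of $W_{i,\iota}$ does not depend on $i$, because it decides whether $\sigma_\iota$ is holomorphic or antiholomorphic. Hence one of the two pairs is adapted at $\iota$ as well. For this pair, the vectors of the same Archimedean type as the one-forms in $\sigma$ are those in $w_1\otimes\calS_V$. So the forms $\vartheta(\varphi)$ project onto these one-forms.
\end{proof}

Let $A'$ be an abelian variety. The quotient of $\Mor(X_V,A')\otimes\Q$ by the locally constant maps is the space of Hodge classes in $H_1(A',\Q)\otimes H^1(X_V,\Q)$. Polarizable Hodge structures are semisimple. So there is a canonical projection $\pr$ onto the Hodge classes, which commutes with pullbacks and preserves rational Hodge substructures. We extend it $\C$-linearly. For a fixed $\gamma\in H_1(A',\C)$ we put
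\[
c(\varphi)=\pr\big(\gamma\otimes[\vartheta(\varphi)]\big).
\]
If $V$ is a plane, we let $a_\varphi\in\Mor^0(X_V,A')\otimes\C$ be the unique element of class $c(\varphi)$. It depends equivariantly on $\varphi$, and its class lies in $H_1(A')\otimes H^1_E(X_V)$.

\begin{proposition}\label{factor}
Let $\ell$ be an admissible line. There is a linear map $P_\ell:\calS_\ell\to A'(\C)\otimes\C$ such that, for every totally positive line $\ell_+$ and a suitable normalization of $\varphi_{\ell\oplus\ell_+}$,
\[
a_{\varphi\otimes\varphi'}([\ell,1])=\theta_0(\varphi')\,P_\ell(\varphi)\qquad(\varphi\in\calS_\ell,\ \varphi'\in\calS_{\ell_+}).
\]
The images of the maps $P_\ell$, for all $W,\mu,\gamma$, span a space containing $\Hcm(A')\otimes\C$.
\end{proposition}

\begin{proof}
We first note that $\calS_V$ has no non-zero $\SU(V)(\A_f)$-invariant functional if $V$ is a plane. Indeed, let $v$ be an inert place at which $V$ is split. Then $\SU(V_v)=\SL_2(F_v)$ acts by the Weil representation of an anisotropic binary form. A functional invariant under the upper unipotent group is a multiple of the value at $0$, and the torus acts non-trivially on that.

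Now let $\tilde V=\ell\oplus\ell_+\oplus\ell_+'$ with two totally positive lines. We lift $c$ to an equivariant map $\varphi\mapsto\tilde a_\varphi$ from $\calS_{\tilde V}$ to $\Mor(X_{\tilde V},A')\otimes\C$. For almost all inert $v$, the spherical vectors of $\omega_v$ form a line, on which the spherical Hecke algebra acts by a character $\epsilon_v$. This is not the degree character, since $\omega_v$ is unitary and has no invariant vector. On locally constant maps which are spherical at $v$, the algebra acts by the degree, because the determinant maps the maximal compact subgroup onto $E^1_v$.

Given $\varphi$, choose any lift $\tilde a$ of $c(\varphi)$, such a place $v$ at which $\varphi$ and $\tilde a$ are spherical, and a Hecke operator $T$ at $v$ with $\epsilon_v(T)=1$ and $\deg T=0$. Then $\tilde a_\varphi=T\tilde a$ is a lift of $c(\varphi)$ fixed by $T$. If $T'$ is a Hecke operator at another such place $v'$, then $(T'-\epsilon_{v'}(T'))\tilde a_\varphi$ is locally constant and fixed by $T$, so it is zero. Thus $\tilde a_\varphi$ has eigencharacter $\epsilon_{v'}$ for almost all inert $v'$. It is the only lift with this property, and therefore it is linear and equivariant in $\varphi$.

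Let $V=\ell\oplus\ell_+$ and $\varphi''\in\calS_{\ell'_+}$. By \eqref{restr}, the difference
\[
\tilde a_{\varphi\otimes\varphi''}|_{X_V}-\theta_0(\varphi'')a_\varphi
\]
is locally constant. It is equivariant in $\varphi\in\calS_V$, so it vanishes by the first remark. The same holds for the plane $\ell\oplus\ell'_+$. Both curves pass through $[\ell,1]$, and we get
\[
\theta_0(\varphi'')\,a_{\varphi\otimes\varphi'}([\ell,1])=\theta_0(\varphi')\,a_{\varphi\otimes\varphi''}([\ell,1])\qquad(\varphi\in\calS_\ell).
\]
Fixing $\ell'_+$ and $\varphi''$ with $\theta_0(\varphi'')=1$ gives the first assertion.

Finally, let $a'\in\Mor^0(X_V,A')$ have its class in $H_1(A')\otimes H^1_E(X_V)$. This class is fixed by $\pr$, and by Proposition \ref{span} it is a sum of tensors $\gamma\otimes[\vartheta(\varphi)]$. So $a'$ is a sum of maps $a_\varphi$, and the last assertion follows from Lemma \ref{compare}.
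\end{proof}

It is convenient to replace $Z(P,P')$ by a bilinear expression. The zero-cycles of degree zero on an abelian variety form a nilpotent ideal for the Pontryagin product \cite{Bl}. So $\log[P]\in\CH_0(A)_\Q$ is defined and additive in $P$. We put
\[
\{P,P'\}=\log[P]\times\log[P']\in\CH_0(A\times A')_\Q
\]
and extend this symbol $\C$-bilinearly. The cycle $\log[P]$ is a fixed linear combination of the points $[kP]$. Hence, for maps $a$ and $a'$ on a projective curve, $(z,z')\mapsto\{a(z),a'(z')\}$ is induced by a correspondence. In particular the function
\[
\{a,a'\}(z)=\{a(z),a'(z)\}
\]
extends linearly to the Picard group.

\begin{proposition}\label{FP}
Let $C$ be a compactified component of $X_{V,K}$, where $V$ is a plane, and let $a\in\Mor^0(X_V,A)\otimes\C$ and $a_\varphi$ be of level $K$. Then $\{a,a_\varphi\}$ vanishes on $\xi_C$ and on the cusps of $C$.
\end{proposition}

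\begin{proof}
If $C$ has cusps, each of them has class $\xi_C$ by the Manin--Drinfeld theorem, and $a$ vanishes there. So let $C$ be compact. We pass to a cover which is a component of the curve $Y$ attached to $B^\times$ at a small level $U$, and we extend the maps by zero. Let $J$ be the Jacobian of $Y$. The algebra $\End(J)_\Q^{\otimes2}$ acts by correspondences on the image of $J(\C)_\Q^{\otimes2}$ in $\CH_0(Y\times Y)_\Q$. For a canonical divisor $\sum_zn_zz$ we consider the element
\[
\delta=\sum_zn_z\,(z-\xi)\times(z-\xi)
\]
of this image, where $\xi$ is the Hodge class of the component of $z$.

Let $R\subset\End(J)_\Q$ be generated by the Hecke operators and the projectors to the components. It is stable under the Rosati involution $\dagger$ and hence semisimple. It contains the projector $e_E$ onto $H^1_E(Y)$ as a central element. Since $a_\varphi$ factors through $e_E$, it suffices to show that $(1\otimes e_E)\delta=0$.

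The two projections of a Hecke correspondence are \'etale, so they pull back the canonical class to the same class. It follows that $T\otimes1-1\otimes T^\dagger$ kills $\delta$ for Hecke operators $T$. The same clearly holds for the projectors to the components, and so it holds for all $T\in R$. These elements generate a left ideal $(R\otimes R)(1-e_0)$ with an idempotent $e_0$. Then $\delta=e_0\delta$. Under Poincar\'e duality, the image of $e_0$ on $H^1(Y)^{\otimes2}$ consists of endomorphisms which commute with $R$.

We have $H^1_E(Y)=\bigoplus_\Pi\Pi_f^U\otimes M_\Pi$, where the $\Pi_f^U$ are distinct irreducible Hecke modules and $M_\Pi=M_\Pi^{1,0}\oplus M_\Pi^{0,1}$ has dimension two. For small $U$, multiplication by $\eta\circ\mathrm{Nrd}$ belongs to $R$. On the summand of $\Pi$ it is the tensor product of an automorphism of $\Pi_f^U$ with the operator which is $1$ on $M_\Pi^{1,0}$ and $-1$ on $M_\Pi^{0,1}$. So an endomorphism of $H^1_E(Y)$ commuting with $R$ preserves the Hodge decomposition. Therefore the summand of the motive $h^1(Y)^{\otimes2}$ cut out by the idempotent $(1\otimes e_E)e_0$ has cohomology of type $(1,1)$. Its transcendental part is finite-dimensional in the sense of Kimura and has no cohomology, so it is zero \cite{Ki}. The summand is thus a sum of Lefschetz motives and carries no zero-cycles.
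\end{proof}

\section{Formal Picard modular forms}\label{sect:formal}

The symmetric space of $G$ is a product of $d$ two-dimensional balls. We realize it as
\[
\frakD=\{(\tau,w)\in\C^d\times\C^d;\; y_j=\Im\tau_j-|w_j|^2>0\text{ for all }j\}.
\]
We identify $W\otimes\R$ with $\C^d$ so that $n(u,b)$ translates $w$ by $u$ and fixes $y$. The element $n(0,b)$ translates $\tau$ by $b$, and $m(\alpha,1)$ maps $(\tau,w)$ to $(\alpha^2\tau,\alpha w)$ for real $\alpha$. For $u\in W$ we write $\frakD_u$ for the polydisc $w=u$. Then $\frakD_0$ is the orbit under $G_1$ of the base point $(i,0)$, whose stabilizer we denote by $K_\infty$.

Let $V^+$ be the positive definite Hermitian plane over $E\otimes\R$. Let $\Phi_\infty$ be the vacuum of $\omega_{V^+,W_3}$, which in the mixed model is the Gaussian times $1$. It is fixed by $\Uni(V^+)$. It is a lowest weight vector of weight $2$ for $G$, on which $K_\infty$ acts by a character $\kappa$. We call a function $f$ on $G(\A)$ \emph{holomorphic} if it transforms by $\kappa$, is invariant under a fixed compact open subgroup $K$, and defines a holomorphic section on $\frakD$ for each $g_f\in G(\A_f)$. In the usual trivialization at the cusp $Ee$ this section is a holomorphic function $f^\flat(\tau,w)$, and $|f|=y_1\cdots y_d\,|f^\flat|$.

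\begin{theorem}\label{conv}
For each totally positive $t\in F$ let $f_t$ be a holomorphic function on $G(\A)$. Assume the following.
\begin{enumerate}
\item[(a)] For $u\in W$, $b\in\A$, $\alpha\in E^\times$ and $\zeta\in E^1$ we have
\[
f_t(n(u,b)g)=\psi(tb)f_t(g),\qquad f_t(m(\alpha,\zeta)g)=f_{t\alpha\bar\alpha}(g).
\]
\item[(b)] For every $g_f\in G(\A_f)$ the series $\sum_tf_t(g_1g_f)$ converges absolutely for $g_1\in G_1(\A)$ and is a cusp form on $G_1$.
\end{enumerate}
Then $f=\sum_tf_t$ converges absolutely on $G(\A)$ and is a cusp form on $G$.
\end{theorem}

At the outset $f$ is defined only over the polydiscs $\frakD_u$. We first prove convergence with polynomial growth, then improve the growth, and finally prove invariance.

Fix an adelic norm on $W_3$ which is invariant under $K_\infty K$ and homogeneous for $|\cdot|_E$. A \emph{cusp} is an isotropic line $c=Ex\subset W_3$. We put $h_c(g)=\|g^{-1}x\|^{-1/d}$ and $h=h_{Ee}$. The function $h$ is left invariant under $\calB(F)$, and for fixed $g_f$ it is proportional to $(y_1\cdots y_d)^{1/d}$. Modulo $\calB(F)$ and $K$, we can always assume that $g_f$ lies in a fixed finite set, that all $y_j$ are comparable to $h(g)$, and that $w$ and $\Re\tau$ are bounded. Then $f_t(g)$ vanishes unless $t$ lies in a fixed lattice. Put $\nu_t(g)=\tr(ty)$. It follows that $\nu_t(g)\gg h(g)$ if $f_t(g)\neq0$, and that the number of such $t$ with $\nu_t(g)\leq x$ is $O((x/h(g))^d)$.

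Let $\rho$ be a smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For a large constant $R\geq 1$, to be fixed in the next proof, we set
\[
f^R(g)=\sum_t\rho(\nu_t(g)/R)f_t(g),\qquad M(r)=\sup_{h(g)\geq r}|f^R(g)|.
\]
The function $f^R$ is continuous and invariant under $\calB(F)$, and it vanishes where $h$ is large. So $M(r)$ is finite for all $r>0$. We also fix a $\Z$-lattice $\Lambda\subset W$ of full rank.

\begin{lemma}\label{sturm}
For each $g_f$ there is a constant $c_0>0$ with the following property. If $q$ is a positive integer and $u\in q^{-1}\Lambda$, then $|f|\leq2M(c_0q^{-2})$ on $\frakD_u\times\{g_f\}$.
\end{lemma}

\begin{proof}
Let $x\in G(\A_f)$ be the finite part of $m(q,1)n(-u,0)$, and let $N$ be the supremum of $|f|$ on $G_1(\A)xg_f$. It is finite by (b), and by (a) it bounds $|f|$ on $\frakD_u\times\{g_f\}$.

For $g\in G_1(\A)xg_f$ consider $k(s)=\sum_tf_t(g)e^{2\pi i\nu_t(g)s}$. Up to a constant factor this is $f^\flat(\tau+sy,0)$, and so $|k(s)|\leq2^dN$ on the line $\Im s=-\frac12$. Let $k_R$ be the Schwartz function for which $\int k_R(s)e^{2\pi i\nu s}ds$ equals $(1-\rho(\nu/R))e^{-\pi\nu}$ for $\nu>0$ and equals $0$ for $\nu\leq0$. Then
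\[
f(g)-f^R(g)=\int_\R k(s-\tfrac i2)\,k_R(s)\,ds.
\]
As $R\to\infty$ we have $\|k_R\|_1\to0$. We fix $R$ with $2^d\|k_R\|_1\leq\frac12$. Then $|f-f^R|\leq N/2$ on $G_1(\A)xg_f$.

The element $x^{-1}$ maps both $e$ and $e'$ into $q^{-1}$ times a fixed lattice. Hence $h(g_1xg_f)\gg q^{-2}h(g_1)$ for $g_1\in G_1(\A)$. By reduction theory for $G_1$, every $G_1(F)$-orbit in $G_1(\A)xg_f$ contains a point with $h\geq c_0q^{-2}$. So (b) gives $N\leq M(c_0q^{-2})+N/2$.
\end{proof}

\begin{lemma}\label{growth}
The series $f$ converges absolutely and locally uniformly. It decays rapidly as $h\to\infty$, and $|f|\ll1+h^{-k}$ for some $k>0$.
\end{lemma}

\begin{proof}
We claim that $M(r)\ll1+M(2r)$. If not, there are $r_n\to0$ with $M(r_n)>n(1+M(2r_n))$. For $n\geq3$ choose $g_n$ with $h(g_n)\geq r_n$ and $|f^R(g_n)|\geq M(r_n)/2$. Then $h(g_n)<2r_n$. Passing to a subsequence, we may assume that all $g_n$ have the same finite part $g_f$. Let $w_n\in\C^d$ and $y_n\in\R_{>0}^d$ be their coordinates. We may also assume that $y_n/r_n$ stays in a compact subset of $\R_{>0}^d$.

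Let $p_n\in\calB(F_\infty)$ be the product of a unipotent element and $m(\sqrt{r_n},1)$ which takes $(iy_n/r_n,0)$ to the point of $g_n$. We define holomorphic functions on $G(F_\infty)$ by
\[
\Psi_n(g)=M(r_n)^{-1}\sum_t\rho(\tr(ty_n)/R)\,f_t(p_ng\,g_f).
\]
On the set $y=y_n/r_n$ we have $|\Psi_n|\leq1$, and $|\Psi_n|\geq\frac12$ at $(iy_n/r_n,0)$. As a function of $\tau$, the function $\Psi_n^\flat$ is a trigonometric polynomial whose frequencies $r_nt$ are bounded independently of $n$. By the Phragm\'en--Lindel\"of principle the $\Psi_n^\flat$ are therefore locally uniformly bounded on $\frakD$. A subsequence converges to a holomorphic function $\Psi^\flat\neq0$.

The sum which defines $\Psi_n$ is an average of translates of $f$ by elements $n(0,b)$, taken against the Fourier transform of $\rho$. These elements preserve each $\frakD_u$. Put $\varepsilon=\sqrt{c_0/2}$. Lemma \ref{sturm} shows that $|\Psi_n|\ll1/n$ on the polydisc over $w$ whenever
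\begin{equation}\label{torsion}
w_n+\sqrt{r_n}\,w\in q^{-1}\Lambda\qquad\text{for some integer }0<q\leq\varepsilon/\sqrt{r_n}.
\end{equation}
Consider the closed subgroups $\{(q\sqrt{r_n},qw_n);\;q\in\Z\}$ of $\R\times\C^d/\Lambda$. A subsequence converges in the Chabauty topology to a closed subgroup. As the torus is compact, the limit projects onto $\R$. So it contains a one-parameter subgroup $\{(s,sv)\}$ with $v\in\C^d$.

Let $0<s<\varepsilon$. There are integers $q_n$ and vectors $l_n\in\Lambda$ with $q_n\sqrt{r_n}\to s$ and $q_nw_n-l_n\to sv$. For any $l\in\Lambda$, the points $(l+l_n-q_nw_n)/(q_n\sqrt{r_n})$ satisfy \eqref{torsion} for large $n$, and they tend to $l/s-v$. Hence the analytic set
\[
\{w\in\C^d;\;\Psi^\flat(\cdot,w)=0\}
\]
contains $l/s-v$ for all $0<s<\varepsilon$. It must then contain the lines $\C l-v$. Their union is dense, so $\Psi^\flat=0$. This contradiction proves the claim. It follows that $M(r)$ grows at most like a power of $1/r$.

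If $\nu_t(g)\leq1$, then $f_t(g)$ is a Fourier coefficient of $b\mapsto f^R(n(0,b)g)$, and so $|f_t(g)|\leq M(h(g))$. If $\nu=\nu_t(g)>1$, we compare with the point at which $y$ is replaced by $y/\nu$, and we find $|f_t(g)|\leq\nu^de^{-2\pi(\nu-1)}M(h(g)/\nu)$. Summation over $t$ gives the lemma.
\end{proof}

By (a), the function $f$ is invariant under $\calB(F)$. For a cusp $c=\gamma^{-1}Ee$ with $\gamma\in G(F)$ we may therefore put $f_c(g)=f(\gamma g)$. We now view $\frakD$ as a product of unit balls. The cusps form a dense subset of the product $\Sigma$ of the boundary spheres. If $\xi,\xi'\in\Sigma$ differ in every coordinate, as distinct cusps do, we let $\frakD_{\xi,\xi'}\subset\frakD$ be the product of the discs cut out by the complex lines through $\xi_j$ and $\xi_j'$. The group $G(F)$ is doubly transitive on the cusps, and an element of $G_1(F)$ exchanges $Ee$ and $Ee'$. So (b) implies that
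\begin{equation}\label{glue}
f_c=f_{c'}\qquad\text{on }\frakD_{c,c'}\times G(\A_f).
\end{equation}
We put $\Ht(g)=\max_ch_c(g)$. This function is $G(F)$-invariant and bounded below by a positive constant.

\begin{lemma}\label{bounded}
We have $|f_c|\ll\Ht^k$, uniformly in $c$.
\end{lemma}

\begin{proof}
It suffices to treat $f$. Let $0<\delta<\frac12$. We claim that for every $g$ there is a cusp $c\neq Ee$ such that $g_\infty$ has distance less than $\delta$ from $\frakD_{Ee,c}$ and $h_c(g)\gg_\delta\Ht(g)^{-1}$.

By reduction theory $g\in G(F)\,m(n,1)_\infty\,\Omega$, with a fixed compact set $\Omega$ and a positive integer $n\ll\Ht(g)^{1/2}$. Since $m(n,1)$ is rational, we can write $g=\gamma\,m(n,1)_f^{-1}g'$ with $\gamma\in G(F)$ and $g'\in\Omega$. By density and compactness there are finitely many cusps $c_i$, depending only on $\delta$, such that for all $g'\in\Omega$ and all $\xi\in\Sigma$ some $\frakD_{\xi,c_i}$ is defined and has distance less than $\delta$ from $g'_\infty$. We apply this to $\xi=\gamma^{-1}Ee$ and take $c=\gamma c_i$. Then $h_c(g)\gg_\delta n^{-2}$, which proves the claim.

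By \eqref{glue} and Lemma \ref{growth}, applied to $f_c$, we have $|f|\ll_\delta\Ht(g)^k$ at a point within distance $\delta$ of $g$. By Cauchy's estimate and homogeneity, $|f|$ changes between these two points by $O(\delta)$ times its supremum on the unit ball around $g$. On this ball $h$ and $\Ht$ change by bounded factors. Let $M'(r)$ be the supremum of $|f|\Ht^{-k}$ on the set $h\geq r$. We have shown that
\[
M'(r)\leq C_\delta+C_1\delta\,M'(r/C_2),
\]
where $C_1$ and $C_2\geq1$ do not depend on $\delta$. Moreover $M'(r)\ll r^{-k}$ for $r\leq1$. We choose $\delta$ with $C_1\delta C_2^k\leq\frac12$ and iterate. This gives $M'(r)\leq2C_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
We show that $f_c$ does not depend on $c$. Fix $g_f$. By Lemma \ref{bounded} the holomorphic functions $f_c^\flat$ are uniformly Lipschitz on compact sets. So for $z$ in a compact set, \eqref{glue} gives
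\[
|f_c^\flat(z)-f_{c'}^\flat(z)|\ll\dist(z,\frakD_{c,c'}).
\]
Let $c_1,c_2$ be two nearby cusps. Let $c'$ tend to the point of $\Sigma$ which is opposite to $c_1$, as seen from $z$, in each coordinate. Then $\dist(z,\frakD_{c_1,c'})$ tends to $0$, and the limit of $\dist(z,\frakD_{c_2,c'})$ is $O(|c_1-c_2|)$. Hence $f_c^\flat(z)$ extends to a locally Lipschitz function $\Psi(z,\xi)$ on $\frakD\times\Sigma$. It is holomorphic in $z$, and $\Psi(z,\xi)=\Psi(z,\xi')$ if $z\in\frakD_{\xi,\xi'}$.

Thus $\Psi$ depends only on $z$ and on the directions $[z_j-\xi_j]\in\mathbb{P}^1$. We view it as a locally Lipschitz function on $\frakD\times(\mathbb{P}^1)^d$. For each $\xi$ it is holomorphic along the holomorphic section $z\mapsto(z,[z-\xi])$. The tangent spaces of the sections through a given point span the whole tangent space. Indeed, if we move $\xi_j$ within the complex line through $z_j$ and $\xi_j$, we get a section through the same point whose derivative differs by a non-zero map into the tangent line of the $j$-th factor $\mathbb{P}^1$. So $\bar\partial\Psi=0$ wherever $\Psi$ is differentiable. A locally Lipschitz function with this property is holomorphic. Hence $\Psi$ is constant along $(\mathbb{P}^1)^d$.

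So $f$ is invariant under $G(F)$. It has moderate growth by Lemma \ref{bounded}, and it is cuspidal because its integral over the elements $n(0,b)$ vanishes.
\end{proof}

\section{The vanishing of the theta lift}\label{sect:lift}

We fix an admissible plane $V$, abelian varieties $A$ and $A'$, data $W,\mu,\gamma$ as in Section \ref{sect:forms}, and a linear functional $l$ on $\CH_0(A\times A')\otimes\C$. For $a\in\Mor^0(X_V,A)\otimes\C$ and $\varphi\in\calS_V$ we consider the function
\[
\beta_{a,\varphi}=l\circ\{a,a_\varphi\}
\]
on $X_V$. We let $G(\A)\times H(\A_f)$ act on the tensor product of $\omega_{V^+,W_3}$ with the finite part $\calS=\calS(V(\A_f))\otimes\calS_V$ of $\omega_{V,W_3}$. Here $V^+$ differs from $V\otimes\R$ exactly at $\iota$.

Every totally positive $t\in F$ is of the form $(x,x)$ with $x\in V$, and $x$ is unique up to $H(F)$. Put $\ell_+=Ex$ and $\ell=x^\perp$. The stabilizer of $x$ is $H_x=\Uni(\ell)$. Choose an isometric embedding of $\ell_+\otimes\R$ into $V^+$, with complement $\ell^+$, and use it to regard $x$ as a vector of $V^+$. We write
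\[
\omega_{V^+,W}\otimes\calS_V=\omega_{\ell_+,W}\otimes\omega_{\ell^+,W}\otimes\calS_\ell,
\]
where the first factor on the right is a global Weil representation. Let $1^*$ be the coefficient of the vacuum on the second factor. By Proposition \ref{factor} there is a unique multiple $\Lambda_x$ of $\theta\otimes1^*\otimes P_\ell$ such that
\begin{equation}\label{Lambda}
\Lambda_x(1\otimes\varphi)=a_\varphi([\ell,1])\qquad(\varphi\in\calS_V).
\end{equation}
The right hand side is invariant under $H_x(F)$, and so $P_\ell$ and $\Lambda_x$ are invariant as well. For $\Phi\in\calS$ and $g\in G(\A)$ we define
\begin{equation}\label{lift}
f_t(g)=\int_{H_x(F)\bs H(\A_f)}l\Big\{a([\ell,h]),\;\Lambda_x\big((\omega(g,h)(\Phi_\infty\otimes\Phi))(x)\big)\Big\}\,dh.
\end{equation}
The group $H_x(F)$ is discrete and cocompact in $H_x(\A_f)$, so the integral is a finite sum. It does not depend on the choice of $x$, by \eqref{Lambda} and the equivariance of $a_\varphi$. It does not depend on the embedding, because $\Phi_\infty$ is fixed by $\Uni(V^+)$.

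\begin{proposition}\label{cusp}
The sum $f(a,\Phi)=\sum_tf_t$ is a holomorphic cusp form on $G$.
\end{proposition}

\begin{proof}
The $f_t$ are holomorphic, since $\Phi_\infty$ is a lowest weight vector. We check (a) of Theorem \ref{conv} with \eqref{mixed}. The operator $r(x\otimes u)$ acts only on the factor $\omega_{\ell_+,W}$, and $\theta$ is invariant under it. This gives the first identity. For $m(\alpha,1)$ the second identity follows from the product formula, as $\Lambda_{\alpha x}=\Lambda_x$. By the last remark of Section \ref{sect:theta}, a rational element $\zeta\in\Uni(W)$ acts on $\omega_{V^+,W}\otimes\calS_V$ like a rational scalar in $\Uni(V^+)\times H(\A_f)$. Each of $\theta$, $1^*$ and $P_\ell$ is invariant under such scalars.

For (b) we may absorb $g_f$ into $\Phi$ and assume that $\Phi=\phi\otimes\varphi$. Let $\phi_\infty$ be the Gaussian on $V^+$. By \eqref{Lambda} we have, for $g_1\in G_1(\A)$,
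\begin{equation}\label{coeff}
f_t(g_1)=\int_{H_x(F)\bs H(\A_f)}\big(\omega(g_1)(\phi_\infty\otimes\phi)\big)(h^{-1}x)\;\beta_{a,\varphi}([\ell,h])\,dh.
\end{equation}
Up to the volume of a small level $K$, this is the value of $\beta_{a,\varphi}$ on the $t$-th term of Kudla's generating series of special divisors on $X_{V,K}$. By \cite{Li1}, Theorem 3.5, every linear functional on the Picard group of $X_{V,K}$ takes this series to an absolutely convergent automorphic form on $G_1$. The constant term of the series is a combination of Hodge classes. By Proposition \ref{FP}, the function $\beta_{a,\varphi}$ defines such a functional and kills the constant term. This proves (b).
\end{proof}

\begin{theorem}\label{vanish}
We have $f(a,\Phi)=0$ for all $a$ and $\Phi$.
\end{theorem}

\begin{proof}
The representation $\Mor^0(X_V,A)\otimes\C$ of $H(\A_f)$ embeds into a sum of copies of $H^1(X_V,\C)$. So we may let $a$ run through a copy of the finite part $\sigma_f$ of a cuspidal representation $\sigma$ of weight $2$. The map $(a,\Phi)\mapsto f(a,\Phi)$ is invariant under $H(\A_f)$ and equivariant under $G(\A_f)$. Suppose that it has a non-zero projection to an irreducible space $\pi$ of cusp forms. Then $\sigma_v^\vee\otimes\pi_v$ is a quotient of the Weil representation of $(V_v,W_{3,v})$ at every finite place. At a real place, $\pi_v$ is the irreducible lowest weight module generated by $\Phi_\infty$. So it is a quotient of the Weil representation of $(V^+_v,W_{3,v})$.

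By Theorem \ref{theta}(i) we have
\[
L^S(s,\pi)=\zeta_E^S(s)\,L^S(s,\sigma^\vee\times\mu^{-1}).
\]
The second factor belongs to a unitary cuspidal representation of $\operatorname{GL}_2$ over $E$, or to a sum of two unitary characters. It has no zero at $s=1$ by \cite{JS}. Hence $L^S(s,\pi)$ has a pole there. By Theorem \ref{theta}(ii), $\pi$ is a quotient of $\omega_{V',W_3}$ for some Hermitian plane $V'$ over $E$. By Theorem \ref{theta}(iii), $V'$ is isometric to $V$ at all finite places and positive definite at all real places. Then $\det V'/\det V$ is a local norm from $E$ at every place except $\iota$. This contradicts the product formula for $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V=\ell\oplus\ell_+$ and $\ell_+=Ex$. By Theorem \ref{vanish} all $f_t$ vanish. So by \eqref{coeff},
\[
\int_{H_x(F)\bs H(\A_f)}\phi(h^{-1}x)\,\beta_{a,\varphi}([\ell,h])\,dh=0
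\]
for all $\phi$. By Witt's theorem, $h\mapsto h^{-1}x$ identifies $H_x(\A_f)\bs H(\A_f)$ with the set of vectors of norm $(x,x)$. Taking for $\phi$ the characteristic function of a small neighborhood of $x$, we get
\[
\int_{H_x(F)\bs H_x(\A_f)}\beta_{a,\varphi}([\ell,h])\,dh=0.
\]
For a character $\nu$ of $E^1\bs E^1(\A_f)$, the function $\nu\circ\det$ is locally constant on $X_V$. We may therefore replace $a$ by $(\nu\circ\det)a$. As $\det:H_x\to E^1$ is an isomorphism, all Fourier coefficients of $h\mapsto\beta_{a,\varphi}([\ell,h])$ vanish. Hence $\beta_{a,\varphi}([\ell,1])=0$.

The functional $l$ is arbitrary and $\theta_0\neq0$. So Proposition \ref{factor} shows that
\[
\{a([\ell,1]),P_\ell(\varphi)\}=0\qquad(\varphi\in\calS_\ell).
\]
This holds for all $\ell_+$ and $a$, and for all $W,\mu,\gamma$. By Lemma \ref{compare} and the last assertion of Proposition \ref{factor}, we conclude that $\{P,P'\}=0$ for $P\in\Hg(A)$ and $P'\in\Hcm(A')$.

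Since $[P]=\exp(\log[P])$, the cycle $Z(P,P')$ is a Pontryagin multiple of $\{P,P'\}$ in $\CH_0(A\times A')_\Q$. It is therefore torsion. It lies in the Albanese kernel, so it is zero by Rojtman's theorem \cite{Roj}. Finally, the Chow groups of a variety over $\overline{\Q}$ inject into those over $\C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. {\bf 1289}, Springer-Verlag (1987), 1--25.

\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{$p$-adic Rankin $L$-series and rational points on CM elliptic curves}, Pacific J. Math. {\bf 260} (2012), 261--303.

\bibitem{Bl} S. Bloch, \emph{Some elementary theorems about algebraic cycles on abelian varieties}, Invent. Math. {\bf 37} (1976), 215--228.

\bibitem{BR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi {\bf 3} (2015), e7. Correction: arXiv:2510.05031.

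\bibitem{CV} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, London Math. Soc. Lecture Note Ser. {\bf 320} (2007), 121--186.

\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\operatorname{GL}(2)$}, Ann. of Math. {\bf 142} (1995), 385--423.

\bibitem{GI} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. {\bf 195} (2014), 509--672.

\bibitem{GL1} E. Gazaki and J. Love, \emph{Torsion phenomena for zero-cycles on a product of curves over a number field}, Res. Number Theory {\bf 10} (2024).

\bibitem{GL2} E. Gazaki and J. Love, \emph{Hyperelliptic curves mapping to abelian varieties and applications to Beilinson's conjecture for zero-cycles}, arXiv:2309.06361.

\bibitem{Gr} R. Greenberg, \emph{On the Birch and Swinnerton-Dyer conjecture}, Invent. Math. {\bf 72} (1983), 241--265.

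\bibitem{HKS} M. Harris, S. Kudla and W. J. Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. {\bf 9} (1996), 941--1004.

\bibitem{JS} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\operatorname{GL}_n$}, Invent. Math. {\bf 38} (1976), 1--16.

\bibitem{Ka} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. {\bf 32} (1977), 235--248.

\bibitem{Ki} S. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. {\bf 331} (2005), 173--201.

\bibitem{KL} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. {\bf 1} (1990), 1229--1253.

\bibitem{Ku1} S. Kudla, \emph{On certain arithmetic automorphic forms for $\SU(1,q)$}, Invent. Math. {\bf 52} (1979), 1--25.

\bibitem{Ku2} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. {\bf 83} (1986), 229--255.

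\bibitem{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. {\bf 140} (1994), 1--80.

\bibitem{Li1} Y. Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, I}, Algebra Number Theory {\bf 5} (2011), 849--921.

\bibitem{Li2} Y. Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. {\bf 9} (2021), 1--147.

\bibitem{Li3} Y. Liu, \emph{Mixed arithmetic theta lifting for unitary groups}. In: Relative Trace Formulas, Simons Symposia, Springer (2021).

\bibitem{Lo} J. Love, \emph{Rational equivalences on products of elliptic curves in a family}, J. Th\'eor. Nombres Bordeaux {\bf 32} (2020), 923--938.

\bibitem{Mi} A. M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008), 717--741.

\bibitem{Ne1} J. Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, London Math. Soc. Lecture Note Ser. {\bf 320} (2007), 471--547.

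\bibitem{Ne2} J. Nekov\'a\v{r}, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. {\bf 64} (2012), 588--668.

\bibitem{Po} A. Pollack, \emph{Automatic convergence for holomorphic modular forms}, arXiv:2603.00838. See also arXiv:2408.16392.

\bibitem{Qi} C. Qiu, \emph{Faber--Pandharipande cycle, real multiplication and torsion points}, arXiv:2409.08989.

\bibitem{Ra} M. Raum, \emph{The geometric unitary Kudla conjecture}, arXiv:2603.04282.

\bibitem{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. {\bf 75} (1984), 383--408.

\bibitem{Roj} A. Rojtman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. {\bf 111} (1980), 553--569.

\bibitem{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. {\bf 28} (2015), 939--983.

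\bibitem{Wu} C. Wu, \emph{Poles of Eisenstein series and theta lifts for unitary groups}, arXiv:2104.11954.

\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies {\bf 184}, Princeton University Press (2013).

\end{thebibliography}
\end{document}
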